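\documentclass{article}

\usepackage{parskip}
\usepackage[top=3cm, bottom=3cm, left=2cm, right=2cm]{geometry}
\usepackage[british]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,urlcolor=blue,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theoremIntro}{Theorem}
\newtheorem{corollaryIntro}[theoremIntro]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\g}{\nabla}
\newcommand{\lap}{\Delta}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Nul}{\mathrm{Nul}}
\newcommand{\Arond}{\mathring{A}}
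\newcommand{\ve}{\varepsilon}
\newcommand{\Egr}{\mathcal{E}_{\mathrm{GR}}}
\newcommand{\Ep}{\mathcal{E}_{\mathrm{P}}}
\newcommand{\Fr}{\mathcal{F}}
\newcommand{\Fd}{\mathcal{F}_{\mathrm{dil}}}
\newcommand{\Qr}{\mathcal{Q}}
\newcommand{\Nr}{\mathcal{N}}
\newcommand{\Hr}{\mathcal{H}}

\numberwithin{equation}{section}

\title{Energy quantisation for Willmore energies in dimension four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove energy quantisation for the critical points of the four-dimensional Willmore energy of Graham--Reichert and Zhang, of the Paneitz energy of the conformal Gauss map, and of every elliptic scale-invariant curvature energy that is polynomial in the second fundamental form and its derivatives, in even dimension $n\geq 4$ and any codimension. A sequence of closed critical immersions whose traceless second fundamental forms are bounded in $L^n$ splits into finitely many bubbles, and no energy is lost in the necks. There is no assumption on the topology, the conformal classes, the residues or the Morse index. We also describe the isolated singularities of critical immersions and prove that the Morse index is stable under bubbling. If the energy is conformally invariant and the first Betti number vanishes, then the bubbles are closed analytic immersions. It follows that the critical values of the Paneitz energy on such manifolds form a set with countable closure.
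\end{abstract}

\section{Introduction}

Bryant \cite{Bry84} deduced from his duality theorem that the energy $\int H^2$ of a Willmore sphere in $\R^3$ is a multiple of $4\pi$. There is no such formula in higher genus, and much of what is known about the set of Willmore surfaces comes from analysis. Kuwert--Sch\"atzle \cite{KS01,KS04} proved an $\ve$-regularity theorem and described point singularities, see also \cite{BR13}. Bernard--Rivi\`ere \cite{BR14} proved that the energy of a sequence of Willmore surfaces is quantised, meaning that it splits without loss among finitely many bubbles, if the conformal classes stay in a compact set. Laurain--Rivi\`ere \cite{LR18} replaced this assumption by a condition on a residue, and Martino \cite{Mar23b} by a bound on the Morse index. Michelat--Rivi\`ere \cite{MiR23} studied the behaviour of the Morse index along such sequences.

In dimension four, the area renormalisation of Graham--Witten \cite{GW99} produces a conformally invariant energy, which was computed by Graham--Reichert \cite{GR20} and Zhang \cite{Zha21} and found earlier for hypersurfaces by Guven \cite{Guv05}. For an immersion $\Phi\colon\Sigma^4\to\R^5$ with second fundamental form $A$ and mean curvature $H=\frac14\tr_gA$, it is
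\begin{equation*}
\Egr(\Phi)=\int_\Sigma\left(|\g H|^2-H^2|A|^2+7H^4\right)\dd\vol_g .
\end{equation*}
Martino \cite{Mar23a} extended to $\Egr$ the identities on which Bryant's theorem rests, by writing it in terms of the conformal Gauss map $Y$ and the Paneitz operator $P_g$. He showed that $\Egr$ is unbounded below on every hypersurface, and he introduced the nonnegative conformally invariant energy
\begin{equation}\label{eq:EP}
\Ep(\Phi)=\int_\Sigma\langle Y,P_gY\rangle\,\dd\vol_g=\int_\Sigma\left(4|\g H|^2+\frac13|\Arond|^4+2|\Arond^2-H\Arond|^2\right)\dd\vol_g ,
\end{equation}
where $\Arond$ is the traceless part of $A$.

The analysis of these energies is recent, and we refer to \cite{LMR25} for a survey. Conservation laws are derived in \cite{Ber25,LMR25}. Martino--Rivi\`ere \cite{MaR25} proved a weak closure theorem for immersions with bounded energy, and Wu--Yan \cite{WY25} a strict inequality for connected sums. Bernard--Lan--Martino--Rivi\`ere \cite{BLMR25} proved that weak critical points are analytic, and Lan \cite{Lan26} studied their regularity in all even dimensions. To our knowledge, neither the singularities nor the degenerations of critical points have been described. We describe both, for the following class of energies.

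Let $n\geq4$ be even, let $d>n$, and set $m\coloneqq\frac n2+1$. A \emph{curvature density} for immersions $\Sigma^n\to\R^d$ is a linear combination of complete contractions of tensors
\begin{equation*}
\g^{l_1}A\otimes\cdots\otimes\g^{l_p}A,\qquad\text{with}\qquad (l_1+1)+\cdots+(l_p+1)=n .
\end{equation*}
The number $p$ of factors is even, since the normal indices are contracted in pairs. We call an energy \emph{admissible} if it has the form
\begin{equation}\label{eq:E}
E(\Phi)=\int_\Sigma e\,\dd\vol_g,\qquad e=|\g^{m-2}H|^2+e',
\end{equation}
where $e'$ is a curvature density whose terms have at least four factors. No sign is imposed on $e'$. By the Codazzi equations and integration by parts, the integral of any curvature density has this form with some constant in front of the first term, so we only ask that this constant be nonzero. Up to a factor, the class contains $\Egr$, $\Ep$, the energies of \cite{BLMR25,WY25}, and the Graham--Witten energies in every even dimension $n\geq 4$, see \cite{GR20}. An immersion is \emph{critical} if it is smooth and solves the Euler--Lagrange system of $E$. Our main result is the following.

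\begin{theoremIntro}\label{th:quantisation}
Let $E$ be admissible and let $\alpha\in(0,1)$. Let $\Phi_k\colon\Sigma_k\to\R^d$ be critical immersions of closed connected $n$-manifolds such that
\begin{equation}\label{eq:hyp}
\sup_k\int_{\Sigma_k}|\Arond|^n\,\dd\vol_g<\infty .
\end{equation}
After passing to a subsequence, there are closed connected manifolds $\Sigma^1,\ldots,\Sigma^I$, finite sets $Z^i\subset\Sigma^i$, critical immersions $\Psi^i\colon\Sigma^i\setminus Z^i\to\R^d$ and homotheties $\Theta^i_k$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The manifold $\Sigma_k$ is obtained from the $\Sigma^i$ by removing small balls around the points of the $Z^i$ and joining the boundary spheres in pairs by necks $\s^{n-1}\times[0,1]$. Each neck joins a point at which one bubble $\Psi^i$ has a finite limit to a point at which another tends to infinity. After reparametrisation, $\Theta^i_k\circ\Phi_k\to\Psi^i$ smoothly on compact subsets of $\Sigma^i\setminus Z^i$.
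\item Each neck is mapped into an annulus $\{r_k^-\leq|y-y_k|\leq r_k^+\}$ with $r_k^-/r_k^+\to0$. With $r=|\Phi_k-y_k|$, it satisfies for every $l\geq0$
\begin{equation}\label{eq:decay}
r^{l+1}|\g^lA|+\frac{|(\Phi_k-y_k)^\perp|}{r}\leq C_l\left[\left(\frac{r_k^-}{r}\right)^\alpha+\left(\frac{r}{r_k^+}\right)^\alpha\right].
\end{equation}
\item We have
\begin{equation*}
\lim_{k\to\infty}E(\Phi_k)=\sum_{i=1}^IE(\Psi^i).
\end{equation*}
The same identity holds for the integral of any curvature density, for instance $|\Arond|^n$.
\end{enumerate}
\end{theoremIntro}

We make three remarks on this statement.
\begin{enumerate}
\item For $\Ep$, the assumption \eqref{eq:hyp} follows from a bound on the energy, by \eqref{eq:EP}. For $\Egr$, a bound on the energy is not enough. Hsiang's minimal hyperspheres in $\s^5$ \cite{Hsi83} are critical and have bounded energy $\Egr=3\,\vol$, but they converge to a hypersurface with conical singularities.
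\item The estimate \eqref{eq:decay} is stronger than the energy identity. It shows that the tangent plane does not turn along a neck, so that the two bubbles have the same tangent plane at the points which the neck joins.
\item The theorem is global. It fails for manifolds with boundary: in Remark \ref{rk:spiral} we give explicit critical annuli on which $\int|A|^n$ tends to zero while $E$ does not.
\end{enumerate}

The second result describes the bubbles near the points of $Z^i$. Here $B_r$ denotes a ball of $\R^d$ centred at the origin.

\begin{theoremIntro}\label{th:removability}
Let $E$ be admissible, and let $\Phi\colon M^n\to B_1\setminus\{0\}$ be a proper critical immersion with $\int_M|A|^n\,\dd\vol_g<\infty$. For small $r$, the set $\Phi^{-1}(B_r)$ has finitely many components. Each of them is the graph, over a punctured neighbourhood of $0$ in a linear $n$-plane, of a map
\begin{equation}\label{eq:expansion}
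u(x)=a\,|x|^2\log|x|+q(x)+O(|x|^s)\qquad\text{for every }s<3,
\end{equation}
where $a$ is a normal vector and $q$ is a quadratic form. If $a=0$, then $u$ extends analytically across the origin.
\end{theoremIntro}

Unlike in dimension two, there are no branch points, and the vector $a$ is the only obstruction to smoothness. It is the flux of a conservation law, and this allows us to show that it vanishes on the bubbles when the necks separate $\Sigma_k$. We call $E$ \emph{conformally invariant} if its value on closed immersions is unchanged by inversions whose centres lie off the image.

\begin{theoremIntro}\label{th:smooth}
In Theorem \ref{th:quantisation}, assume that $E$ is conformally invariant and that $b_1(\Sigma_k)=0$. Then the composition of each $\Psi^i$ with an inversion extends to an analytic critical immersion $\hat\Psi^i\colon\Sigma^i\to\R^d$. The manifold $\Sigma_k$ is a connected sum of $\Sigma^1,\ldots,\Sigma^I$, and
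\begin{equation*}
\lim_{k\to\infty}\left(E(\Phi_k)-E(\s^n)\right)=\sum_{i=1}^I\left(E(\hat\Psi^i)-E(\s^n)\right),
\end{equation*}
where $E(\s^n)$ is the energy of a round sphere.
\end{theoremIntro}

We have $\Egr(\s^4)=8\pi^2$ and $\Ep(\s^4)=0$. Theorem \ref{th:smooth} gives the following substitute for Bryant's quantisation of the energy of spheres.

\begin{corollaryIntro}\label{co:spectrum}
Let $\mathcal S$ be the set of critical values of $\Ep$ on immersions into $\R^5$ of closed connected four-manifolds with $b_1=0$. Every limit point of $\mathcal S$ is a finite sum of elements of $\mathcal S$, and the closure of $\mathcal S$ is countable. For any conformally invariant admissible energy and any $\Lambda$, the values taken on closed connected critical immersions with $b_1=0$ and $\int|\Arond|^n\leq\Lambda$ also form a set with countable closure.
\end{corollaryIntro}

We do not know whether $\mathcal S$ is discrete, nor whether a vector $a\neq0$ can appear at a neck that does not separate.

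Finally, the decay \eqref{eq:decay} prevents the necks from contributing to the Morse index. We write $\Ind$ and $\Nul$ for the index and the nullity of the second variation of $E$ on normal fields. For a bubble, they are computed in the Hilbert space defined in Section \ref{sub:hardy}.

\begin{theoremIntro}\label{th:index}
In Theorem \ref{th:quantisation}, we have for large $k$
\begin{equation*}
\sum_{i=1}^I\Ind(\Psi^i)\leq\Ind(\Phi_k)\leq\Ind(\Phi_k)+\Nul(\Phi_k)\leq\sum_{i=1}^I\left(\Ind(\Psi^i)+\Nul(\Psi^i)\right)<\infty .
\end{equation*}
In particular, the index and the nullity of a closed connected critical immersion are bounded in terms of $E$ and $\int|\Arond|^n$.
\end{theoremIntro}

Let us explain the main step. Near a plane, the Euler--Lagrange system linearises to $\lap^mu=0$. On a long annulus, all solutions grow or decay at a definite rate, except for the linear maps and the maps $x\mapsto\log|x|\,bx$, where $b$ is a matrix. The latter describe a slowly turning plane, and they are the only way to lose energy. Their flux for the conservation law associated with dilations is a \emph{positive} multiple of $|b|^2$. On a single neck this flux need not vanish. We therefore consider together all the necks lying over one annulus of $\R^d$. They bound a compact region, so their fluxes add up to zero, and positivity excludes the turning of each of them.

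The use of a Pohozaev identity in necks comes from harmonic maps, see for instance \cite{LW98}. The interpretation of the conservation laws of Willmore surfaces through Noether's theorem is due to Bernard \cite{Ber16}. The closest work to our neck analysis is that of Li--Yin \cite{LY24} and Li--Yin--Zhou \cite{LYZ24}, who study Willmore surfaces by a three-circle argument and express the possible loss of energy through residues. The proof of Theorem \ref{th:index} follows the scheme of Da Lio--Gianocca--Rivi\`ere \cite{DGR22}.

\textbf{Structure of the paper:} In Section \ref{se:immersions}, we write the Euler--Lagrange system for graphs and draw the consequences of \eqref{eq:hyp}. In Section \ref{se:estimates}, we prove an $\ve$-regularity estimate and compute the fluxes. Section \ref{se:necks} contains the decay estimate on necks. We prove Theorem \ref{th:removability} in Section \ref{se:singularities}, Theorems \ref{th:quantisation} and \ref{th:smooth} and Corollary \ref{co:spectrum} in Section \ref{se:quantisation}, and Theorem \ref{th:index} in Section \ref{se:index}. Two lemmas on polyharmonic functions are proved in Appendix \ref{se:poly}.

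\section{Immersions in $\R^d$}\label{se:immersions}

\subsection{Fundamental forms and notation}

Let $\Phi\colon\Sigma^n\to\R^d$ be an immersion with induced metric $g$. Its second fundamental form $A$ takes values in the normal bundle, and we set $H=\frac1n\tr_gA$ and $\Arond=A-gH$. We write $\g$ for the Levi-Civita and normal connections, and $V^\top$ and $V^\perp$ for the tangential and normal parts of a vector $V$. For a tangent vector $X$, we have
\begin{equation}\label{eq:perp}
\g_X\Phi^\perp=-A(X,\Phi^\top).
\end{equation}
We omit $\dd\vol_g$ from integrals when there is no ambiguity. An admissible energy $E$ is fixed, and constants may depend on $n$, $d$ and $E$. For a map $u$ defined near $0\in\R^n$ but not at $0$, the notation $u=O(|x|^s)$ includes the bounds $|D^lu|\leq C_l|x|^{s-l}$ for all $l$. Recall that $2m=n+2$.

\subsection{The Euler--Lagrange system}

A normal variation $w$ changes $H$ by $\frac1n\lap w$, up to terms containing $A$. Hence the Euler--Lagrange operator of \eqref{eq:E} is a nonzero multiple of
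\begin{equation*}
\mathcal W=\lap^{m-1}H+\mathcal R,
\end{equation*}
where $\mathcal R$ is a sum of contractions of at least three factors $\g^{l_i}A$ with $\sum(l_i+1)=2m-1$.

Consider the graph of a map $u$ from a domain of $\R^n$ to $\R^{d-n}$. Then $\g^lA$ is the normal part of $(0,D^{l+2}u)$, plus products of at least two derivatives of $u$ of order at least two, with coefficients analytic in $Du$. The map $z\mapsto(0,z)^\perp$ is an isomorphism onto the normal space. So the graph is critical if and only if
\begin{equation}\label{eq:EL}
g^{i_1j_1}\cdots g^{i_mj_m}\,\partial_{i_1}\partial_{j_1}\cdots\partial_{i_m}\partial_{j_m}u=\sum c(Du)\,D^{l_1}u\cdots D^{l_p}u .
\end{equation}
In this finite sum, the coefficients $c$ are analytic, $p\geq2$, $l_i\geq2$ and $\sum(l_i-1)=2m-1$. In particular, the right-hand side has order at most $2m-1$, and the system is elliptic with scalar principal part. Since $g^{ij}-\delta^{ij}$ vanishes when $Du=0$, we can also write \eqref{eq:EL} as
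\begin{equation}\label{eq:N}
\lap^mu=\Nr(u),
\end{equation}
where $\lap$ is the flat Laplacian. Each term of $\Nr(u)$ is an analytic function of $Du$ times a product of at least two factors $D^{l_i}u$, now with $l_i\geq1$, and again $\sum(l_i-1)=2m-1$.

\subsection{Bounds given by the traceless second fundamental form}

The next lemma does not use the equation. Its first part is a variant of the argument of Chern--Lashof \cite{CL57}, as used by Shiohama--Xu \cite{SX94}.

\begin{lemma}\label{lm:bounds}
Let $\Phi$ be an immersion of a closed connected manifold $\Sigma^n$ with $\int_\Sigma|\Arond|^n\leq\Lambda$. For all $y\in\R^d$ and $r>0$, we have
\begin{equation*}
\int_\Sigma|A|^n+\int_\Sigma\frac{|(\Phi-y)^\perp|^n}{|\Phi-y|^{2n}}+\frac{\vol\big(\Phi^{-1}(B_r(y))\big)}{r^n}\leq C(1+\Lambda).
\end{equation*}
Moreover, $\int_\Sigma|A|^n\geq C^{-1}$.
\end{lemma}

\begin{proof}
For almost every $\nu\in\s^{d-1}$, the height function $\Phi\cdot\nu$ is a Morse function. Let $c_i(\nu)$ be the number of its critical points of index $i$. Then $1\leq c_n\leq c_{n-1}+1$. By the area formula, $\int_{\s^{d-1}}c_i$ is the integral of $|\det(A\cdot\nu)|$ over the part of the unit normal bundle where $A\cdot\nu$ has index $i$. The inequality $c_n\geq1$ gives the last assertion.

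If $A\cdot\nu$ has index $n-1$, then it has eigenvalues of both signs, so $|\det(A\cdot\nu)|\leq C|\Arond|^n$. At a point where $|\Arond|\leq|H|/4$ and $H\neq0$, every unit normal with $\nu\cdot H\leq-|H|/2$ gives index $n$ and $|\det(A\cdot\nu)|\geq(|H|/4)^n$. Thus $\int|H|^n\leq C(1+\Lambda)$, which bounds the first term.

Let $y\notin\Phi(\Sigma)$, and let $\tilde\Phi$ be the composition of $\Phi$ with an inversion centred at $y$. The measure $|\Arond|^n\,\dd\vol_g$ is the same for $\Phi$ and $\tilde\Phi$, and
\begin{equation}\label{eq:inversion}
|\tilde H|^n\,\dd\vol_{\tilde g}=\left|H+2\,\frac{(\Phi-y)^\perp}{|\Phi-y|^2}\right|^n\dd\vol_g .
\end{equation}
The bound on the first term, applied to $\Phi$ and to $\tilde\Phi$, bounds the second term. By Fatou's lemma, this remains true for $y\in\Phi(\Sigma)$.

Finally, if $\Phi(x)\in B_r(y)$, then the average of $|(\Phi(x)-z)^\perp|^n|\Phi(x)-z|^{-2n}$ over $z\in B_{2r}(y)$ is at least $C^{-1}r^{-n}$. Averaging the second term over these centres bounds the third.
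\end{proof}

\section{Local estimates and conservation laws}\label{se:estimates}

\subsection{An $\ve$-regularity estimate}

\begin{proposition}\label{pr:eps}
There is $\ve_0>0$ with the following property. Let $\Phi$ be a critical immersion, and let $B$ be a relatively compact geodesic ball of centre $x$ and radius $r$. If $\int_B|A|^n\leq\ve_0$, then
\begin{equation*}
r^{l+1}|\g^lA|(x)\leq C_l\|A\|_{L^n(B)}\qquad\text{for all }l\geq0 .
\end{equation*}
\end{proposition}

\begin{proof}
Set $\phi\coloneqq\sum_{l=0}^n|\g^lA|^{1/(l+1)}$, which scales like the inverse of a length. We claim that $(r-\mathrm{dist}(x,\cdot))\,\phi\leq1$ on $B$ if $\ve_0$ is small.

Otherwise there are counterexamples with $\int_B|A|^n\to0$. In each of them, let $p$ be a maximum point of $(r-\mathrm{dist}(x,\cdot))\,\phi$, and rescale so that $\phi(p)=1$. The geodesic ball of centre $p$ and radius $\frac12$ then lies in $B$, and $\phi\leq2$ on it. So a neighbourhood of $p$ is the graph of a map $u$ over a disc of fixed radius in the tangent plane, and $u$ is bounded in $C^{n+2}=C^{2m}$. The coefficients and the right-hand side of \eqref{eq:EL} are therefore uniformly Lipschitz. By the Schauder estimates, $u$ is bounded in $C^{2m,1/2}$ on a smaller disc, and a subsequence converges there in $C^{2m}$. The limit has $A=0$ and $\phi(p)=1$, a contradiction.

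Now rescale so that $r=1$. By the claim and the Schauder estimates, a neighbourhood of $x$ is the graph of a map $u$ over a disc of fixed radius, with bounds on all derivatives. In each term on the right of \eqref{eq:EL}, we regard all factors but one as coefficients. Then, for every affine map $\ell$, the difference $u-\ell$ solves a linear elliptic system whose coefficients are bounded in every $C^l$. Interior estimates and the Poincar\'e inequality bound all derivatives of $D^2u$ at the centre by $C_l\inf_\ell\|u-\ell\|_{L^2}\leq C_l\|A\|_{L^n(B)}$.
\end{proof}

\subsection{Fluxes}\label{sub:flux}

Let $\Phi$ be a critical immersion of a cylinder $W\simeq\s^{n-1}\times(0,1)$, with one end called inner and the other outer. Let $\chi$ be a smooth function equal to $1$ near the inner end and to $0$ near the outer end. For an infinitesimal similarity $X$ of $\R^d$, we define the \emph{flux}
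\begin{equation*}
\Fr_X(W)\coloneqq\int_W\left.\frac{\dd}{\dd s}\right|_{s=0}(e\,\dd\vol_g)\big(\Phi+s\chi\,X\circ\Phi\big).
\end{equation*}
The density $e\,\dd\vol_g$ is pointwise invariant under similarities, so the integrand is supported in the support of $\dd\chi$. Since $\Phi$ is critical, the flux does not depend on $\chi$. We write $\Fd$ for the flux of $X(y)=y$, and $\Fr_z$ for the flux of a constant field $z$. Under a dilation of $\Phi$, we have
\begin{equation}\label{eq:scaling}
\Fd(\Phi/r)=\Fd(\Phi),\qquad\text{and}\qquad\Fr_z(\Phi/r)=r\,\Fr_z(\Phi).
\end{equation}

\begin{lemma}\label{lm:sum}
Let $\Phi$ be a critical immersion of a closed manifold $\Sigma$. Let $W_1,\ldots,W_J$ be disjoint cylinders in $\Sigma$ whose inner ends form the boundary of a compact region disjoint from the cylinders. Then $\sum_j\Fr_X(W_j)=0$.
\end{lemma}

\begin{proof}
The cut-off functions extend, by $1$ on this region and by $0$ elsewhere, to a smooth function $\chi$ on $\Sigma$. The sum is the first variation of $E$ in the direction $\chi\,X\circ\Phi$.
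\end{proof}

Consider now the graph of a map $u$ over the annulus $\{\frac12<|x|<2\}$, and fix a radial cut-off function $\chi$. The formula for the flux then makes sense for every $u$, and it is a smooth function of $u\in C^{2m}$. The quadratic part of $e\,\dd\vol_g$ at $u=0$ is
\begin{equation*}
e_0(u)\,\dd x=n^{-2}\,|D^{m-2}\lap u|^2\,\dd x .
\end{equation*}
The immersion $(1+s\chi)(x,u)$ is the graph of the map $u_s$ given by $u_s((1+s\chi)x)=(1+s\chi)u(x)$, which is linear in $u$. For $z\in\R^{d-n}$, the immersion $(x,u)+s\chi(0,z)$ is the graph of $u+s\chi z$. Hence, for small $\|u\|=\|u\|_{C^{2m}}$,
\begin{equation}\label{eq:flux_lin}
\Fd(u)=\Fd^0(u)+O(\|u\|^3),\qquad\text{and}\qquad\Fr_z(u)=\Fr_z^0(u)+O(\|u\|^2).
\end{equation}
Here the quadratic form $\Fd^0$ and the linear form $\Fr^0_z$ are obtained by replacing $e\,\dd\vol_g$ with $e_0\,\dd x$.

\begin{lemma}\label{lm:flux}
There are constants $\kappa>0$ and $\kappa'\neq0$ such that the following hold.
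\begin{enumerate}[label=(\roman*)]
\item If $b_0,b\colon\R^n\to\R^{d-n}$ are linear maps and $u(x)=(b_0+b\log|x|)\,x$, then $\Fd^0(u)=\kappa|b|^2$.
\item If $q$ is a quadratic form and $u(x)=a|x|^2\log|x|+q(x)$, then $\Fr^0_z(u)=\kappa'\,a\cdot z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Set $t=\log|x|$. For $u=f(t)\,x$, where $f$ takes values in linear maps, we have
\begin{equation*}
\lap u=(f''+nf')\,\frac{x}{|x|^2}.
\end{equation*}
After integration over the spheres, $e_0(u)\,\dd x$ becomes $L\,\dd t$, where $L$ is a quadratic form with constant coefficients in $f',f'',\ldots,f^{(m)}$. If $f'=b$ is constant, then
\begin{equation*}
L=\int_{\s^{n-1}}\left|D^{m-2}\left(\frac{bx}{|x|^2}\right)\right|^2=\kappa|b|^2 ,
\end{equation*}
by invariance under rotations. We have $\kappa>0$, because $bx/|x|^2$ is not a polynomial when $b\neq0$.

Let $f=b_0+bt$ on $[t_0,t_1]$. To first order in $s$, the variation replaces $f$ by $f-s\chi b$ and the interval by $[t_0+s,t_1]$. The change of interval contributes $-\kappa|b|^2$. The change of $L$ is $-2\kappa|b|^2\chi'$ plus constant multiples of $\chi'',\ldots,\chi^{(m)}$, and it integrates to $2\kappa|b|^2$. The sum is $\kappa|b|^2$.

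(ii) Since $\lap\chi$ has compact support, integration by parts gives
\begin{equation*}
\Fr_z^0(u)=\frac{2(-1)^m}{n^2}\int(\lap^{m-1}u\cdot z)\,\lap\chi\;\dd x .
\end{equation*}
We have $\lap^{m-1}q=0$, and $\lap^{m-1}(|x|^2\log|x|)$ is a nonzero multiple of $|x|^{2-n}$. Finally, $\int|x|^{2-n}\lap\chi\,\dd x=-(n-2)|\s^{n-1}|$.
\end{proof}

\section{Necks}\label{se:necks}

\subsection{Sheets over an annulus}\label{sub:sheets}

We measure the distance of an immersion from a union of planes through the origin by the scale-invariant function
\begin{equation*}
\omega(t)\coloneqq\sup_{\{|\Phi|=e^t\}}\left(|\Phi|\,|A|+\frac{|\Phi^\perp|}{|\Phi|}\right).
\end{equation*}
A \emph{$\delta$-neck} is a proper critical immersion $\Phi\colon W\to\{e^{t_0}<|y|<e^{t_1}\}$ with $\omega\leq\delta$. The manifold $W$ need not be connected, and we call its components \emph{sheets}.

\begin{lemma}\label{lm:level}
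Let $\Gamma$ be a compact component of $\{|\Phi|=r\}$. Assume that $|\Phi|\,|A|\leq\delta$ on $\Gamma$ and that $|\Phi^\perp|\leq\delta r$ at one point $p\in\Gamma$. Let $P=\dd\Phi(T_p\Sigma)$. If $\delta$ is small, then $\Gamma$ is a smooth hypersurface of diameter at most $5r$. Along $\Gamma$, we have $|\Phi^\perp|\leq C\delta r$, and the tangent plane of $\Phi$ is $C\delta$-close to $P$. The orthogonal projection to $P$, followed by the radial projection, is a diffeomorphism from $\Gamma$ to the unit sphere of $P$.
\end{lemma}

\begin{proof}
Let $r=1$. By \eqref{eq:perp}, we have $|\Phi^\perp|\leq C\delta$ along every path in $\Gamma$ of length at most $10$ starting at $p$. On the set covered by these paths, the level is regular, and its second fundamental form in $\s^{d-1}$ is bounded by $C\delta$. Its sectional curvature is therefore at least $\frac12$. By the Bonnet--Myers theorem, this set is all of $\Gamma$ and has diameter at most $5$. The tangent plane of $\Phi$ thus varies by at most $C\delta$ on $\Gamma$, so the projection is a local diffeomorphism. It is a covering of $\s^{n-1}$, which is simply connected.
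\end{proof}

On a $\delta$-neck with $\delta$ small, the function $|\Phi|$ has no critical point. By Lemma \ref{lm:level}, its gradient flow identifies each sheet with $\s^{n-1}\times(t_0,t_1)$, and each sheet has volume comparable to $r^n$ over $\{r<|y|<2r\}$. Fix a point $p$ of a sheet, at the level $t_*$, and let $P$ be the linear plane parallel to the tangent plane at $p$. Moving first in the level of $p$ and then along a flow line, we see that the tangent planes at the level $t$ differ from $P$ by at most
\begin{equation}\label{eq:tilt}
C\,\omega(t_*)+C\left|\int_{t_*}^t\omega\right| .
\end{equation}
On any interval around $t_*$ where this quantity is small, the levels project to nested star-shaped hypersurfaces of $P$. The sheet is then the graph of a map $u$ over $P$, and $|Du|$ is bounded by a multiple of \eqref{eq:tilt}. Since $\Phi^\perp$ is the normal part of $(0,u-x\cdot Du)$, the quantities $|\Phi^\perp|$ and $|u-x\cdot Du|$ are comparable.

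\subsection{Decay when the total flux vanishes}

We orient each sheet so that its inner end is the one nearer to the origin. The following proposition is the main step of the paper.

\begin{proposition}\label{pr:neck}
For every $\alpha\in(0,1)$ and every integer $J$, there is $\delta>0$ with the following property. Consider a $\delta$-neck over $\{e^{t_0}<|y|<e^{t_1}\}$ with at most $J$ sheets $W_j$, such that $\sum_j\Fd(W_j)=0$. Then
\begin{equation*}
\omega(t)\leq\Omega(t)\coloneqq e^{-\alpha(t-t_0)}+e^{-\alpha(t_1-t)}\qquad\text{for all }t\in(t_0,t_1).
\end{equation*}
\end{proposition}

\begin{proof}
Otherwise, for each $k$ there is a $\frac1k$-neck with at most $J$ sheets and zero total flux for which $M_k\coloneqq\sup\omega/\Omega>1$. Choose a level where $\omega/\Omega\geq M_k/2$, and rescale so that it is $t=0$. We have $\Omega(0)\leq2\omega(0)\leq2/k$, so $t_0\to-\infty$ and $t_1\to+\infty$. Set $\eta_k\coloneqq\omega(0)>0$. Since $\Omega(t)\leq e^{\alpha|t|}\Omega(0)$, we have
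\begin{equation*}
\omega(t)\leq2\eta_k\,e^{\alpha|t|}\qquad\text{for all }t\in(t_0,t_1).
\end{equation*}

We may assume that the number of sheets is constant. By \eqref{eq:tilt}, the $j$-th sheet contains the graph of a map $u_{k,j}$ over annuli which exhaust a punctured linear plane. We identify this plane with $\R^n$ by a rotation, which does not change the flux of the sheet. On these annuli,
\begin{equation*}
|Du_{k,j}|+\frac{|u_{k,j}|}{|x|}\leq C\eta_k\,e^{\alpha|\log|x||}.
\end{equation*}
By Proposition \ref{pr:eps}, the higher derivatives of $u_{k,j}/\eta_k$ are locally bounded. A subsequence thus converges smoothly on compact subsets of $\R^n\setminus\{0\}$ to a map $h_j$. Since $\Nr$ is at least quadratic and $\eta_k\to0$, the equation \eqref{eq:N} gives
\begin{equation*}
\lap^mh_j=0,\qquad\text{with}\qquad|h_j(x)|\leq C|x|\,e^{\alpha|\log|x||}.
\end{equation*}
By Lemma \ref{lm:liouville}, we have $h_j(x)=(b_{0,j}+b_j\log|x|)\,x$ for some linear maps $b_{0,j}$ and $b_j$. By \eqref{eq:flux_lin} and Lemma \ref{lm:flux},
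\begin{equation*}
0=\lim_{k\to\infty}\eta_k^{-2}\sum_j\Fd(W_j)=\sum_j\Fd^0(h_j)=\kappa\sum_j|b_j|^2 .
\end{equation*}
So every $b_j$ vanishes and every $h_j$ is linear. Then $D^2h_j=0$ and $h_j-x\cdot Dh_j=0$ for all $j$. This gives $\omega(0)/\eta_k\to0$, which contradicts the definition of $\eta_k$.
\end{proof}

\begin{remark}\label{rk:spiral}
The condition on the flux cannot be removed. For $\beta\in\R$, consider the spiral
\begin{equation*}
\Phi_\beta\colon\R^n\setminus\{0\}\to\C^n,\qquad\Phi_\beta(x)=|x|^{i\beta}x .
\end{equation*}
It is critical for every admissible energy. Indeed, it is equivariant under $O(n)$ and under the similarities $y\mapsto e^{(1+i\beta)t}y$. These symmetries force $\mathcal W=c\,|x|^{-n-2}(i\Phi_\beta)^\perp$ for some constant $c$. They also show that the integral defining the flux of $X(y)=iy$ is the same for $\chi(x)$ and $\chi(2x)$. So the first variation vanishes in the direction $(\chi(x)-\chi(2x))\,i\Phi_\beta$, and taking $\chi$ radial and monotone gives $c=0$.

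On the annulus $\{0<\log|x|<\beta^{-2}\}$, as $\beta\to0$, we have $\int|A|^n=O(|\beta|^{n-2})\to0$, whereas $E\to n\kappa>0$.
\end{remark}

\section{Isolated singularities}\label{se:singularities}

In this section, we prove Theorem \ref{th:removability}. Let $\Phi\colon M\to B_1\setminus\{0\}$ be as in its statement. By Proposition \ref{pr:eps}, we have $|\Phi|\,|A|\to0$ as $|\Phi|\to0$.

\subsection{Decomposition into sheets}

\begin{lemma}\label{lm:punctured}
For small $r$, the set $\Phi^{-1}(B_r)$ is a finite union of sheets $\s^{n-1}\times(-\infty,\log r)$, and $\omega(t)\to0$ as $t\to-\infty$.
\end{lemma}

\begin{proof}
Fix a small $\delta$. Choose a regular value $r_0$ of $|\Phi|$ such that $|\Phi|\,|A|\leq\delta$ on $\{|\Phi|\leq r_0\}$. On this set, the Hessian of $|\Phi|^2$ is positive definite, so its critical points are isolated minima. Hence the ascending gradient line from a point $x$ that is not critical reaches the level $r_0$. We parametrise it by $r=|\Phi|$. Its velocity is $r\,\Phi^\top/|\Phi^\top|^2$, so \eqref{eq:perp} gives
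\begin{equation}\label{eq:flow}
\left|\frac{\dd}{\dd r}|\Phi^\perp|\right|\leq|\Phi|\,|A|\leq\delta .
\end{equation}
Thus $|\Phi^\perp|\leq2\delta r$ on the part of the line where $r\geq|\Phi(x)|/\delta$. By Lemma \ref{lm:level}, the components of the levels crossed by this part form a sheet on which $|\Phi^\perp|\leq C\delta|\Phi|$.

The level $r_0$ has finitely many components. For each component $\Gamma$ on which $|\Phi^\perp|\leq C\delta|\Phi|$, let $r_\Gamma\geq0$ be the infimum of the radii down to which the descending flow of $\Gamma$ preserves this inequality. We have shown that the line from $x$ ends on a component with $r_\Gamma\leq|\Phi(x)|/\delta$, provided that $|\Phi(x)|<\delta r_0$. If $|\Phi(x)|$ is small enough, this forces $r_\Gamma=0$, and $x$ lies on the infinite sheet generated by $\Gamma$. These sheets are closed in $\{|\Phi|\leq r_0\}$, so they contain every point at which $|\Phi|$ is small. Integrating \eqref{eq:flow} from $r=0$ gives $|\Phi^\perp|=o(|\Phi|)$ on them.
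\end{proof}

\subsection{Asymptotic expansion and removability}

\begin{proof}[Proof of Theorem \ref{th:removability}]
Consider one of the sheets given by Lemma \ref{lm:punctured}. Its flux $\Fd$ can be computed at any scale. Since $\omega(t)\to0$, it vanishes by \eqref{eq:scaling} and \eqref{eq:flux_lin}. Fix $\alpha\in(\frac12,1)$. We apply Proposition \ref{pr:neck} with $J=1$ and let $t_0\to-\infty$, to obtain $\omega(t)\leq Ce^{\alpha t}$. By \eqref{eq:tilt}, the tangent planes converge as $t\to-\infty$, and the sheet is a graph over the limit plane. By Proposition \ref{pr:eps}, we have $u=O(|x|^{1+\alpha})$.

The structure of $\Nr$ gives $\lap^mu=O(|x|^{1+2\alpha-2m})$, and $1+2\alpha>2$. Since $\alpha$ is arbitrary, Lemma \ref{lm:asymptotics} yields \eqref{eq:expansion}. There is no constant or linear term, because $u=O(|x|^{1+\alpha})$.

Assume that $a=0$. We show by induction that for every $s$ there is a polynomial $P$ such that $u=P+O(|x|^s)$. Suppose that this holds for some $s>2$. Then $P$ vanishes to second order at the origin, so both $|D^lu|$ and $|D^lP|$ are bounded by $C|x|^{2-l}$. As each term of $\Nr$ has at least two factors, we obtain
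\begin{equation*}
\Nr(u)-\Nr(P)=O(|x|^{s+1-2m}).
\end{equation*}
The map $\Nr(P)$ is smooth at the origin, and $\lap^m$ is surjective on polynomials. So there is a polynomial $P'$, without terms of degree less than $2m$, such that $\lap^m(u-P')=O(|x|^{s+1-2m})$. By Lemma \ref{lm:asymptotics}, $u$ is a polynomial up to $O(|x|^{s+1/2})$; the logarithmic term is absent since $a=0$. This completes the induction. Hence $u$ extends smoothly across the origin. It solves the analytic elliptic system \eqref{eq:EL}, so it is analytic \cite{Mor58}.
\end{proof}

\begin{lemma}\label{lm:residue}
In \eqref{eq:expansion}, we have $\kappa'\,a\cdot z=\Fr_z$ for every vector $z$ orthogonal to the plane.
\end{lemma}

\begin{proof}
On the annulus $\{\frac12<|x|<2\}$, we have
\begin{equation*}
\frac{u(rx)}{r}=r\left(a|x|^2\log|x|+a|x|^2\log r+q(x)\right)+o(r)\qquad\text{in }C^{2m}.
\end{equation*}
By \eqref{eq:scaling}, \eqref{eq:flux_lin} and Lemma \ref{lm:flux}, we obtain $r\Fr_z=r\kappa'\,a\cdot z+o(r)$ as $r\to0$.
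\end{proof}

\section{Energy quantisation}\label{se:quantisation}

\subsection{The bubble tree}\label{sub:tree}

\begin{proof}[Proof of Theorem \ref{th:quantisation}]
We rescale so that $\Phi_k(\Sigma_k)$ has diameter $1$. Let $\mu_k$ be the image under $\Phi_k$ of the measure $|A|^n\,\dd\vol_g$. By Lemma \ref{lm:bounds}, its mass is bounded, and we may assume that $\ve_0$ is less than this mass. The same lemma gives a bound $J$ on the number of sheets of any neck of $\Phi_k$, with any centre. Let $\delta$ be given by Proposition \ref{pr:neck} for $\alpha$ and $J$. Constants may now depend on $\alpha$ and on the bound in \eqref{eq:hyp}.

\emph{Step 1: the centres.} For $y\in\Phi_k(\Sigma_k)$, set
\begin{equation*}
\rho(y)\coloneqq\sup\{r:\mu_k(B_r(y))\leq\ve_0\}\in(0,1].
\end{equation*}
This function is $1$-Lipschitz. Let $y^1_k$ minimise $\rho$. Once $y_k^1,\ldots,y_k^j$ are chosen, let $y_k^{j+1}$ minimise $\rho$ among the points $y$ of the image such that $|y-y^i_k|\geq3\rho(y)$ for all $i\leq j$, if there are any. The radii $\rho^j_k\coloneqq\rho(y^j_k)$ are nondecreasing in $j$. So the closed balls of centres $y^j_k$ and radii $\rho^j_k$ are disjoint. Each has mass at least $\ve_0$, and the process stops after a bounded number of steps.

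Every point $y$ of the image is excluded by a first centre $y^j_k$, for which $|y-y^j_k|<3\rho(y)$ and $\rho^j_k\leq\rho(y)$. Proposition \ref{pr:eps} therefore gives
\begin{equation}\label{eq:pointwise}
|\g^lA|\leq C_l\left(\min_j\left(\rho^j_k+|\Phi_k-y^j_k|\right)\right)^{-l-1}\qquad\text{on }\Sigma_k .
\end{equation}

\emph{Step 2: the scales.} Fix a centre $y^j_k$. We call a radius $r\in[\rho^j_k,1]$ \emph{special} if $r$ is equal to $\rho^j_k$, to $1$ or to one of the distances $|y^j_k-y^i_k|$, or if the function $\omega$ of $\Phi_k-y^j_k$ exceeds $\delta$ at $t=\log r$.

Consider a radius of the last kind such that none of the distances $|y^j_k-y^i_k|$ lies in $[r/2,2r]$. By \eqref{eq:pointwise} and \eqref{eq:perp}, the quantity whose supremum defines $\omega$ exceeds $\delta/2$ on a geodesic ball of radius $C^{-1}\delta r$. Hence
\begin{equation*}
\int_{\{r/2<|\Phi_k-y^j_k|<2r\}}\left(|A|^n+\frac{|(\Phi_k-y^j_k)^\perp|^n}{|\Phi_k-y^j_k|^{2n}}\right)\geq C^{-1}\delta^{2n}.
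\end{equation*}
By Lemma \ref{lm:bounds}, the special radii thus lie in a bounded number of intervals of the form $[r,2r]$. We choose one special radius in each interval, for each centre. After passing to a subsequence, we obtain finitely many sequences of balls, which we index by letters $a,b$ and whose centres and radii we denote by $y^a_k$ and $\sigma^a_k$. We may assume that all ratios $\sigma^b_k/\sigma^a_k$ and $|y^b_k-y^a_k|/\sigma^a_k$ converge in $[0,\infty]$.

Suppose that $|y^b_k-y^a_k|/\sigma^a_k$ is bounded. We say that $a$ and $b$ are equivalent if $\sigma^b_k/\sigma^a_k$ has a finite positive limit, and we write $b\prec a$ if the limit is zero. We keep one sequence in each equivalence class. The elements above $b$ are equivalent to balls centred at $y^b_k$, so they are totally ordered. We thus obtain a finite tree, whose root we take of radius $1$.

Let $b$ be a child of $a$. Every special radius of the centre $y^b_k$ is at most $C\sigma^b_k$ or at least $\sigma^a_k/C$. So, for a fixed large $R$ and all large $k$, the immersion $\Phi_k-y^b_k$ is a $\delta$-neck over the annulus
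\begin{equation}\label{eq:annulus}
R\,\sigma^b_k<|y|<\sigma^a_k/R .
\end{equation}
Let $S^a$ be the set of the limits of $(y^b_k-y^a_k)/\sigma^a_k$, as $b$ runs over the children of $a$. Distinct children $b$ and $b'$ give distinct limits. Indeed, $|y^b_k-y^{b'}_k|$ is zero or a special radius of both centres. If it were $o(\sigma^a_k)$, it would be at most $C\sigma^b_k$ and at most $C\sigma^{b'}_k$, and then $b$ and $b'$ would be equivalent or comparable. For $R$ large, $\Sigma_k$ is therefore the disjoint union of the necks \eqref{eq:ann} defined below and of the \emph{cores}
\begin{equation*}
K^a_k\coloneqq\Phi_k^{-1}\Big(\bar B_{R\sigma^a_k}(y^a_k)\setminus\bigcup_{b\text{ child of }a}B_{\sigma^a_k/R}(y^b_k)\Big).
\end{equation*}
The necks are the preimages of the translated annuli \eqref{eq:annulus}, that is,
\begin{equation}\label{eq:ann}
N^b_k\coloneqq\{r_k^-<|\Phi_k-y^b_k|<r_k^+\},\qquad r_k^-=R\,\sigma^b_k,\qquad r_k^+=\sigma^a_k/R .
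\end{equation}

\emph{Step 3: the necks.} The inner ends of all the sheets of $N^b_k$ form the boundary of the compact region $\{|\Phi_k-y^b_k|\leq r_k^-\}$. By Lemma \ref{lm:sum}, their fluxes for the dilation centred at $y_k^b$ add up to zero. Proposition \ref{pr:neck} then gives \eqref{eq:decay} for $l=0$. The estimates for $l\geq1$ follow from Proposition \ref{pr:eps}, and from \eqref{eq:pointwise} near the ends. The necks in the statement of the theorem are the individual sheets.

\emph{Step 4: the bubbles.} Fix $a$, and consider the immersions $(\Phi_k-y^a_k)/\sigma^a_k$. If the rescaled centre $y^j_k$ stays bounded and $\rho^j_k/\sigma^a_k\to0$, then this centre converges to a point of $S^a$. So \eqref{eq:pointwise} bounds all derivatives of the second fundamental form over compact subsets of $\R^d\setminus S^a$. The volume is locally bounded by Lemma \ref{lm:bounds}. By the compactness theorem for immersions with bounded second fundamental form \cite{Lan85,Bre15}, a subsequence converges smoothly, after reparametrisation, to a proper critical immersion into $\R^d\setminus S^a$.

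Over a neighbourhood of a point of $S^a$, the limit consists of the limits of the sheets of the corresponding neck. The same holds near infinity if $a$ is not the root, and the limit is bounded if $a$ is the root. By \eqref{eq:decay} and \eqref{eq:tilt}, each limit sheet is a graph over a punctured disc or over the exterior of a disc. So the limit has finitely many components, and each of them is a closed manifold with finitely many points removed. We define the $\Psi^i$ to be all these components, for all $a$. This proves (i) and (ii).

\emph{Step 5: the energy.} Every term of a curvature density $\tilde e$ has at least two factors. By \eqref{eq:decay}, we have for $R'\geq1$
\begin{equation*}
\int_{\{R'r_k^-<|\Phi_k-y^b_k|<r_k^+/R'\}}|\tilde e|\leq C\int_{R'r_k^-}^{r_k^+/R'}\left[\left(\frac{r_k^-}{r}\right)^{2\alpha}+\left(\frac{r}{r_k^+}\right)^{2\alpha}\right]\frac{\dd r}{r}\leq C\,(R')^{-2\alpha}.
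\end{equation*}
The convergence is smooth on the complement of these regions. Letting $k\to\infty$ and then $R'\to\infty$, we see that $\tilde e$ is integrable on the bubbles and that (iii) holds.
\end{proof}

\subsection{Conformally invariant energies}

From now on in this section, $E$ is conformally invariant. Every small piece of an immersion is part of a closed immersion, so inversions preserve the Euler--Lagrange system locally. For $n=4$, the following identity is \cite[Theorem 1.3]{WY25}.

\begin{lemma}\label{lm:ends}
Let $\hat\Psi$ be an immersion of a closed manifold, and let $\iota$ be an inversion whose centre has $p$ preimages under $\hat\Psi$. Then
\begin{equation*}
E(\hat\Psi)=E(\iota\circ\hat\Psi)+p\,E(\s^n).
\end{equation*}
\end{lemma}

\begin{proof}
Take the centre to be $0$, and let $z$ be a unit vector that is not tangent to $\hat\Psi$ at any of the $p$ preimages. For small $\ve>0$, the immersion $\iota\circ(\hat\Psi+\ve z)$ is closed and has energy $E(\hat\Psi)$. As $\ve\to0$, it converges to $\iota\circ\hat\Psi$ away from the preimages. At distance comparable to $\ve$ from each preimage, it converges after rescaling to the inversion of a plane that misses the origin, which is a round sphere minus a point. At an intermediate distance $r$, the immersion $\hat\Psi+\ve z$ is a graph over a linear plane whose rescaled $C^l$ norms are at most $C_l(\ve/r+r)$, and so is its inversion. The energy of the region $\{R\ve<r<1/R\}$ is thus at most $CR^{-2}$.
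\end{proof}

\begin{proof}[Proof of Theorem \ref{th:smooth}]
Fix $i$. Let $\iota$ be an inversion whose centre lies neither in the closure of the image of $\Psi^i$ nor in the image of any $\Theta^i_k\circ\Phi_k$. By \eqref{eq:decay} and \eqref{eq:inversion}, the second fundamental form of $\iota\circ\Psi^i$ is in $L^n$. So Theorem \ref{th:removability} applies to $\iota\circ\Psi^i$ near each point of $Z^i$, including those where $\Psi^i$ tends to infinity.

A small cylinder around such a point is the smooth limit of cylinders in the closed critical immersions $\iota\circ\Theta^i_k\circ\Phi_k$. Since $b_1(\Sigma_k)=0$, each of these cylinders separates $\Sigma_k$. By Lemma \ref{lm:sum}, its fluxes $\Fr_z$ vanish, and so do those of the limit. By Lemma \ref{lm:residue}, we have $a=0$. Hence $\iota\circ\Psi^i$ extends to an analytic critical immersion $\hat\Psi^i$ of $\Sigma^i$.

As every neck separates, the graph whose vertices are the bubbles and whose edges are the necks is a tree. So $\Sigma_k$ is a connected sum of the $\Sigma^i$, and there are $I-1$ necks. By Theorem \ref{th:quantisation}(i), this is also the total number of points at which the bubbles tend to infinity. By Theorem \ref{th:quantisation}(iii) and Lemma \ref{lm:ends}, we obtain
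\begin{equation*}
\lim_{k\to\infty}E(\Phi_k)=\sum_{i=1}^IE(\hat\Psi^i)-(I-1)\,E(\s^n).\qedhere
\end{equation*}
\end{proof}

\subsection{Critical values}

\begin{proof}[Proof of Corollary \ref{co:spectrum}]
Let $\Phi$ be a critical immersion of a closed manifold. Nearby immersions are normal graphs over $\Phi$, and on these $E$ is an analytic functional with an elliptic Euler--Lagrange system. The Lyapunov--Schmidt reduction, as in \cite{Sim83}, identifies the nearby critical points with those of an analytic function of finitely many variables. Such a function has only one critical value near a given critical point. So $E$ is locally constant on the set of critical immersions, for the $C^\infty$ topology. This set is second countable, and there are countably many closed manifolds up to diffeomorphism. Hence $E$ has countably many critical values.

By Theorem \ref{th:smooth}, every limit of values $E(\Phi_k)-E(\s^n)$, under the assumptions \eqref{eq:hyp} and $b_1(\Sigma_k)=0$, is a finite sum of numbers $E(\hat\Psi^i)-E(\s^n)$. The summands $\Sigma^i$ again have $b_1=0$. The set of all such sums is countable, which proves the last assertion. For $\Ep$, we have $\Ep(\s^4)=0$ and $\int|\Arond|^4\leq3\,\Ep$, so the argument applies to every convergent sequence in $\mathcal S$.
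\end{proof}

\section{Stability of the Morse index}\label{se:index}

We keep the notation of Section \ref{sub:tree}. By \eqref{eq:decay} and \eqref{eq:tilt}, after increasing $R$ we may assume that each sheet of each neck is a graph of small slope over a single plane.

\subsection{The second variation and a Hardy inequality}\label{sub:hardy}

We define two functions $\varrho$ and $\tau$ on $\Sigma_k$. On the core $K^a_k$, we set $\varrho=\sigma^a_k$ and $\tau=1$. On the neck $N^b_k$, with $r=|\Phi_k-y^b_k|$, we set
\begin{equation*}
\varrho=r,\qquad\text{and}\qquad\tau=1+\min\left(\log\frac{r}{r_k^-},\ \log\frac{r_k^+}{r}\right).
\end{equation*}
After rescaling, they converge to functions $\varrho$ and $\tau$ on the bubbles. For a normal field $w$ along $\Phi_k$ or along a bubble, we set
\begin{equation*}
|w|_*^2\coloneqq\sum_{l<m}\varrho^{2l-2m}|\g^lw|^2,\qquad\text{and}\qquad\|w\|^2\coloneqq\int|\g^mw|^2+\int\tau^{-2}|w|_*^2 .
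\end{equation*}
These integrals do not change when the immersion and $w$ are dilated by the same factor. Let $\Hr(\Psi^i)$ be the Hilbert space of normal fields along $\Psi^i$ with $\|w\|<\infty$. Smooth fields with compact support are dense in it. To see this, multiply $w$ by $\chi(\tau/L)$, where $\chi$ is a cut-off function, and let $L\to\infty$. The error is controlled by the part of $\|w\|^2$ carried by $\{\tau\geq L\}$.

Let $\Qr(w)=\frac{\dd^2}{\dd s^2}\big|_{s=0}E(\Phi+sw)$ be the second variation at a critical immersion. The term of \eqref{eq:E} that is quadratic in $A$ contributes $\frac2{n^2}\int|\g^{m-2}\lap w|^2$. Up to curvature terms, which are quadratic in $A$, this equals $\frac2{n^2}\int|\g^mw|^2$. Every other term of $\Qr$ contains at least two factors $\g^lA$, because the normal indices are contracted in pairs. By homogeneity, it contains at most $2m-2$ derivatives of $w$. After integration by parts, we obtain
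\begin{equation}\label{eq:Q}
\Qr(w)=\frac{2}{n^2}\int|\g^mw|^2+\sum_{l,l'<m}\int c_{ll'}(\g^lw,\g^{l'}w),\qquad\text{with}\qquad|c_{ll'}|\leq Ce^{-2\alpha\tau}\varrho^{l+l'-2m}.
\end{equation}
The bound on the coefficients follows from \eqref{eq:decay}. It holds uniformly along the $\Phi_k$, and along the bubbles. In particular, $\Qr$ is continuous on $\Hr(\Psi^i)$, and we define $\Ind(\Psi^i)$ and $\Nul(\Psi^i)$ to be its index and nullity on this space.

\begin{lemma}\label{lm:garding}
There are constants $C$ and $T$, independent of $k$, such that every normal field $w$ along $\Phi_k$, and every $w\in\Hr(\Psi^i)$, satisfies
\begin{equation*}
\|w\|^2\leq C\,\Qr(w)+C\int_{\{\tau\leq T\}}|w|_*^2 .
\end{equation*}
\end{lemma}

\begin{proof}
Consider a sheet of a neck, with polar coordinates $x=e^t\theta$ in its plane, and set $f_l\coloneqq e^{(l-1)t}|\g^lw|$. Since $2m=n+2$, the measure $\varrho^{2l-2m}|\g^lw|^2\,\dd\vol_g$ is comparable to $f_l^2\,\dd t\,\dd\theta$. Kato's inequality gives
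\begin{equation*}
\left|\partial_tf_l-(l-1)f_l\right|\leq Cf_{l+1}.
\end{equation*}
We write $\|\cdot\|_2$ for the norm of $L^2(\dd t\,\dd\theta)$ on the sheet, and $\beta^2\coloneqq\int_{\{\tau\leq2\}}|w|_*^2$, which controls the boundary terms after averaging. For $2\leq l<m$, we integrate from the outer end and use Young's inequality for convolutions. This gives
\begin{equation*}
\|f_l\|_2\leq C\|f_{l+1}\|_2+C\beta .
\end{equation*}
For $l=1$, we apply the one-dimensional Hardy inequality on each half of the sheet. For $l=0$, we integrate from the inner end and use that $\tau$ is Lipschitz in $t$. We obtain
\begin{equation*}
\|f_1/\tau\|_2\leq C\|f_2\|_2+C\beta,\qquad\text{and}\qquad\|f_0/\tau\|_2\leq C\|f_1/\tau\|_2+C\beta .
\end{equation*}
Hence $\|w\|^2\leq C\int|\g^mw|^2+C\beta^2$. By \eqref{eq:Q}, we have for $T$ large
\begin{equation*}
\|w\|^2\leq C\,\Qr(w)+C\int_{\{\tau\leq T\}}|w|_*^2+CT^2e^{-2\alpha T}\|w\|^2,
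\end{equation*}
and the last term can be absorbed. A compactly supported field along $\Psi^i$ can be transplanted to $\Phi_k$ by the smooth convergence. So the inequality passes to such fields, and then to $\Hr(\Psi^i)$ by density.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{th:index}]
Let $\Hr$ be the direct sum of the spaces $\Hr(\Psi^i)$, with the sum $\Qr_\infty$ of the second variations. By Lemma \ref{lm:garding} and Rellich's theorem, $\Qr_\infty$ is a compact perturbation of a coercive form. So its index and nullity are finite. Their sum is the largest dimension of a subspace on which $\Qr_\infty\leq0$. The same is true of the second variation $\Qr_k$ at $\Phi_k$.

By density, there is a space of compactly supported fields, of dimension $\sum_i\Ind(\Psi^i)$, on which $\Qr_\infty$ is negative definite. Transplanting it to $\Phi_k$ proves the first inequality.

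For the upper bound, suppose that along a subsequence there are spaces $V_k$ of dimension $p$ on which $\Qr_k\leq0$. By Lemma \ref{lm:garding}, we have $\|w\|^2\leq C\int_{\{\tau\leq T\}}|w|_*^2$ on $V_k$. Choose a basis of $V_k$ that is orthonormal for the quadratic form $\int_{\{\tau\leq T\}}|w|_*^2$. After rescaling, a subsequence of each basis vector converges on every bubble, weakly in $W^{m,2}_{\mathrm{loc}}$ and strongly in $W^{m-1,2}_{\mathrm{loc}}$. The limits lie in $\Hr$ and are still orthonormal, so they span a space $V$ of dimension $p$.

Let $w\in V$ be the limit of $w_k\in V_k$. In \eqref{eq:Q}, the first term is lower semicontinuous. The second term converges, because the region $\{\tau\geq L\}$ contributes at most $CL^2e^{-2\alpha L}\|w_k\|^2$ to it for large $L$. Hence $\Qr_\infty(w)\leq\liminf\Qr_k(w_k)\leq0$, and therefore
\begin{equation*}
p\leq\sum_{i=1}^I\left(\Ind(\Psi^i)+\Nul(\Psi^i)\right).
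\end{equation*}
Finally, a sequence satisfying \eqref{eq:hyp} along which $\Ind+\Nul$ tends to infinity would contradict this inequality. This proves the last assertion.
\end{proof}

\appendix

\section{Polyharmonic functions}\label{se:poly}

Throughout this appendix, $2m=n+2$.

\begin{lemma}\label{lm:liouville}
Let $\alpha<1$, and let $h$ solve $\lap^mh=0$ on $\R^n\setminus\{0\}$ with $|h(x)|\leq C|x|\,e^{\alpha|\log|x||}$. Then $h(x)=(b_0+b\log|x|)\,x$ for some linear maps $b_0$ and $b$.
\end{lemma}

\begin{proof}
Write $x=e^t\theta$, and let $Y_\ell$ be a spherical harmonic of degree $\ell$. We have
\begin{equation*}
\lap(|x|^sY_\ell)=(s-\ell)(s+\ell+n-2)\,|x|^{s-2}Y_\ell .
\end{equation*}
Iterating this identity and using $2(m-1)=n$, we find
\begin{equation*}
\lap^m\left(e^tf(t)Y_\ell\right)=e^{(1-2m)t}\,\prod_{j=0}^{m-1}\left(\partial_t^2-(\ell-1+2j)^2\right)f(t)\;Y_\ell .
\end{equation*}
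The characteristic roots are integers. The root $0$ occurs only for $\ell=1$, where it is double. Each coefficient $f$ of $e^{-t}h$ in an expansion in spherical harmonics solves the corresponding ordinary differential equation, and $|f|\leq Ce^{\alpha|t|}$. So $f=0$ if $\ell\neq1$, and $f$ is affine if $\ell=1$.
\end{proof}

\begin{lemma}\label{lm:asymptotics}
Let $s_0>1$ and $s>2$. Let $u$ be a smooth map on a punctured ball of $\R^n$ with $u=O(|x|^{s_0})$ and $\lap^mu=O(|x|^{s-2m})$. For every $s'<s$, there are a vector $a$ and a polynomial $P$ such that
\begin{equation*}
u=a\,|x|^2\log|x|+P+O(|x|^{s'}).
\end{equation*}
\end{lemma}

\begin{proof}
We may assume that $s$ is not an integer. Let $f$ be the product of the pointwise function $\lap^mu$ with a cut-off function equal to $1$ near the origin. It is integrable, since $s-2m>-n$. Near the origin, the distribution $\lap^mu-f$ is supported at $0$. Let $\phi$ be a test function with $\phi(0)=0$, and multiply it by a cut-off function at scale $r$. The value of the distribution on $\phi$ is unchanged, and it is at most $Cr^{s_0-1}+o(1)$ as $r\to0$. So this distribution is a multiple of the Dirac mass.

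The fundamental solution $G$ of $\lap^m$ is a multiple of $|x|^2\log|x|$. Hence $u$ is the sum of $G*f$, a multiple of $G$, and a map that is smooth near the origin. Let $j$ be the integer part of $s$. We subtract from $G(x-y)$ its Taylor polynomial of degree $j$ in $x$. The integrals $\int D^lG(-y)f(y)\,\dd y$ converge for $l\leq j$, so this subtracts a polynomial from $G*f$. Splitting the remaining integral into the regions $|y|<2|x|$ and $|y|>2|x|$, we bound it by $C|x|^s\,|\log|x||$. The bounds on its derivatives follow from interior estimates on annuli.
\end{proof}

\begin{thebibliography}{BLMR25}

\bibitem[Ber16]{Ber16} Y. Bernard. Noether's theorem and the Willmore functional. \emph{Adv. Calc. Var.} 9, 2016.

\bibitem[Ber25]{Ber25} Y. Bernard. Structural equations for critical points of conformally invariant curvature energies in 4d. arXiv:2509.01179.

\bibitem[BLMR25]{BLMR25} Y. Bernard, T. Lan, D. Martino and T. Rivi\`ere. The regularity of critical points to scale-invariant curvature energies in dimension 4. arXiv:2511.01765.

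\bibitem[BR13]{BR13} Y. Bernard and T. Rivi\`ere. Singularity removability at branch points for Willmore surfaces. \emph{Pacific J. Math.} 265, 2013.

\bibitem[BR14]{BR14} Y. Bernard and T. Rivi\`ere. Energy quantization for Willmore surfaces and applications. \emph{Ann. of Math.} 180, 2014.

\bibitem[Bre15]{Bre15} P. Breuning. Immersions with bounded second fundamental form. \emph{J. Geom. Anal.} 25, 2015.

\bibitem[Bry84]{Bry84} R. L. Bryant. A duality theorem for Willmore surfaces. \emph{J. Differential Geom.} 20, 1984.

\bibitem[CL57]{CL57} S.-S. Chern and R. K. Lashof. On the total curvature of immersed manifolds. \emph{Amer. J. Math.} 79, 1957.

\bibitem[DGR22]{DGR22} F. Da Lio, M. Gianocca and T. Rivi\`ere. Morse index stability for critical points to conformally invariant Lagrangians. Preprint, 2022.

\bibitem[GR20]{GR20} C. R. Graham and N. Reichert. Higher-dimensional Willmore energies via minimal submanifold asymptotics. \emph{Asian J. Math.} 24, 2020.

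\bibitem[GW99]{GW99} C. R. Graham and E. Witten. Conformal anomaly of submanifold observables in AdS/CFT correspondence. \emph{Nuclear Phys. B} 546, 1999.

\bibitem[Guv05]{Guv05} J. Guven. Conformally invariant bending energy for hypersurfaces. \emph{J. Phys. A} 38, 2005.

\bibitem[Hsi83]{Hsi83} W.-Y. Hsiang. Minimal cones and the spherical Bernstein problem. I. \emph{Ann. of Math.} 118, 1983.

\bibitem[KS01]{KS01} E. Kuwert and R. Sch\"atzle. The Willmore flow with small initial energy. \emph{J. Differential Geom.} 57, 2001.

\bibitem[KS04]{KS04} E. Kuwert and R. Sch\"atzle. Removability of point singularities of Willmore surfaces. \emph{Ann. of Math.} 160, 2004.

\bibitem[Lan26]{Lan26} T. Lan. Regularity of critical immersions for scale-invariant curvature energies in even dimensions. arXiv:2609.39606.

\bibitem[LMR25]{LMR25} T. Lan, D. Martino and T. Rivi\`ere. The analysis of Willmore surfaces and its generalizations in higher dimensions. arXiv:2511.01777.

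\bibitem[Lan85]{Lan85} J. Langer. A compactness theorem for surfaces with $L_p$-bounded second fundamental form. \emph{Math. Ann.} 270, 1985.

\bibitem[LR18]{LR18} P. Laurain and T. Rivi\`ere. Energy quantization of Willmore surfaces at the boundary of the moduli space. \emph{Duke Math. J.} 167, 2018.

\bibitem[LY24]{LY24} Y. Li and H. Yin. 3-circle theorem for Willmore surface I. Preprint, 2024.

\bibitem[LYZ24]{LYZ24} Y. Li, H. Yin and J. Zhou. 3-circle theorem for Willmore surfaces II: degeneration of the complex structure. Preprint, 2024.

\bibitem[LW98]{LW98} F.-H. Lin and C. Wang. Energy identity of harmonic map flows from surfaces at finite singular time. \emph{Calc. Var. Partial Differential Equations} 6, 1998.

\bibitem[Mar23a]{Mar23a} D. Martino. A duality theorem for a four-dimensional Willmore energy. arXiv:2308.11433.

\bibitem[Mar23b]{Mar23b} D. Martino. Energy quantization for Willmore surfaces with bounded index. Preprint, 2023.

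\bibitem[MaR25]{MaR25} D. Martino and T. Rivi\`ere. Weak immersions with second fundamental form in a critical Sobolev space. arXiv:2510.10594.

\bibitem[MiR23]{MiR23} A. Michelat and T. Rivi\`ere. Morse index stability of Willmore immersions I. arXiv:2306.04608.

\bibitem[Mor58]{Mor58} C. B. Morrey. On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations. I. \emph{Amer. J. Math.} 80, 1958.

\bibitem[SX94]{SX94} K. Shiohama and H. Xu. Rigidity and sphere theorems for submanifolds. \emph{Kyushu J. Math.} 48, 1994.

\bibitem[Sim83]{Sim83} L. Simon. Asymptotics for a class of non-linear evolution equations, with applications to geometric problems. \emph{Ann. of Math.} 118, 1983.

\bibitem[WY25]{WY25} N. Wu and Z. Yan. Energy reduction for fourth order Willmore energy. arXiv:2504.08105.

\bibitem[Zha21]{Zha21} Y. Zhang. Graham--Witten's conformal invariant for closed four dimensional submanifolds. \emph{J. Math. Study} 54, 2021.

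\end{thebibliography}

\end{document}
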